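\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\G}{\mathrm{G}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lh}{\mathfrak{h}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Sol}{\mathcal{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

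\title{Large symmetry and nearly parallel \( \G_2 \)-metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the closed, simply-connected nearly parallel \( \G_2 \)-manifolds
whose automorphism group has dimension at least eight: such a manifold is
homogeneous, Sasaki-Einstein, or one of exactly two exceptions. The bound is
sharp. The essential case is a cohomogeneity one action of \( \SU(2)^3 \), where
the intrinsic torsion of the orbits obeys an autonomous system in three
variables. We prove that the solutions leaving a singular orbit trace a monotone
spiral when they reach the orbit of maximal volume, and deduce that precisely
four of them close up. This settles a problem of Podest\`a.
\end{abstract}

\maketitle

\section{Introduction}

The classification of homogeneous nearly parallel \( \G_2 \)-manifolds is due to
Friedrich, Kath, Moroianu and Semmelmann \cite{FKMS}, who also showed that, on a
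compact manifold, an automorphism group of dimension at least ten must act
transitively. These manifolds are the links of cones with holonomy in
\( \Spin(7) \), and it is natural to ask what lies just below the threshold.
Cleyton and Swann \cite{CS} treated cohomogeneity one actions of simple groups,
and found only the round metric to be complete. Podest\`a \cite{Pod} then took up
the nine-dimensional group \( \SU(2)^3 \), which also acts on the Bryant-Salamon
manifold \( S^3\times\bR^4 \) \cite{BS}. He constructed a one-parameter family of
invariant nearly parallel structures on that space, and left open the problem of
deciding which of them extend to a closed manifold. The round and the squashed
seven-sphere give two that do, and his numerical evidence suggested that there
might be no others. The inhomogeneous examples constructed more recently have much
smaller groups, such as \( \SO(4) \) in the work of Salamon and Singhal \cite{SS}
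and tori in \cite{Glue}.

In this paper we solve Podest\`a's problem, and with it the classification problem
for automorphism groups of dimension at least eight. A principal orbit of
\( \SU(2)^3 \) is a copy of \( S^3\times S^3 \), and an invariant
\( \SU(3) \)-structure on it amounts to a triangle in the complex plane. The
intrinsic torsion is a binary cubic whose roots are the directions of the three
sides. We use a technique of Conti and Madsen \cite{CM}, who encoded invariant
torsion by a cubic in their study of torsion-free metrics, evolved the cubic, and
recovered the structure by factorising it. In the nearly parallel setting this
leads to the system
\[
h'=-1-h^2-|\ell|^2,\qquad \ell'=\bigl(-4h+\tfrac83i\bigr)\ell+2\bar\ell^{\,2}
\]
for a real function \( h \) and a complex function \( \ell \).

The solutions that start at a singular orbit depend on a real parameter \( c \).
As in the work of B\"ohm \cite{Bohm} and of Foscolo and Haskins \cite{FH}, we stop
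them at the orbit of maximal volume, where \( h=0 \), and try to match them in
pairs. Continuity arguments of this kind can produce solutions, but they do not
count them. Our main step is to prove that, on this orbit, \( |\ell| \) is a
strictly increasing function of \( c \), whilst the argument \( \chi \) of
\( \ell^3 \) is strictly decreasing. The first fact forces every closed solution
to have a reflection symmetry. The second reduces the count to finding the range
of \( \chi \), whose supremum turns out to be \( 4\pi \). All the estimates are
done by hand, and the outcome is Table~\ref{table:four}.

\begin{table}[htp]
\centering
\begin{tabular}{ccccl}
\toprule
 & \( \chi \) & \( c \) & manifold & metric\\
\midrule
\( M_0 \) & \( \pi/2 \) & \( 1 \) & \( S^7 \) & round\\
\( M_1 \) & \( 3\pi/2 \) & \( 1/9 \) & \( S^7 \) & squashed\\
\( M_2 \) & \( 5\pi/2 \) & \( c_2<1/9 \) & \( S^3\times S^4 \) & inhomogeneous\\
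\( M_3 \) & \( 7\pi/2 \) & \( c_3<c_2 \) & \( S^7 \) & inhomogeneous\\
\bottomrule
\end{tabular}
\caption{All closed, simply-connected solutions with \( \SU(2)^3 \)-symmetry.}
\label{table:four}
\end{table}

The last result of the paper, Theorem~\ref{thm:main}, states that a closed,
simply-connected nearly parallel \( \G_2 \)-manifold with an automorphism group of
dimension at least eight is homogeneous, Sasaki-Einstein, or isomorphic to
\( M_2 \) or \( M_3 \). In particular, exactly two inhomogeneous, simply-connected
links of cones with holonomy equal to \( \Spin(7) \) have this much symmetry. The
number eight cannot be lowered, because the \( 3 \)-Sasakian manifolds of Boyer,
Galicki and Mann \cite{BGM} give rise to infinitely many such links with a
seven-dimensional group of isometries.

\section{The principal orbits: triangles and cubics}

We normalise nearly parallel \( \G_2 \)-structures by
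\( d\varphi=4{*\varphi} \); the metric is then Einstein with scalar curvature
\( 42 \). Near a hypersurface, with \( t \) the signed distance from it, we have
\[
\varphi=dt\wedge\omega+\re\Omega,\qquad
{*\varphi}=\tfrac12\omega^2-dt\wedge\im\Omega,
\]
where \( \omega=\frac i2\sum\theta_a\wedge\bar\theta_a \) and
\( \Omega=\theta_1\wedge\theta_2\wedge\theta_3 \) for a unitary coframe
\( \theta_a \). The nearly parallel condition becomes the following system
\cite{FIMU}, in which \( d \) acts along the hypersurfaces and a prime denotes
\( \partial/\partial t \):
\begin{equation}\label{eq:nhf}
d\re\Omega=2\omega^2,\qquad \re\Omega'=d\omega-4\im\Omega.
\end{equation}

Let \( G=\SU(2)^3 \), and let \( H \) be the diagonal subgroup. We identify
\( G/H \) with \( S^3\times S^3\subset\bH\times\bH \) through
\( (p_1,p_2)=(g_1g_3^{-1},g_2g_3^{-1}) \). Let \( e_a \) and \( f_a \) be the
imaginary components of \( -2\bar p_1dp_1 \) and \( -2\bar p_2dp_2 \), so that
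\( de_1=e_2\wedge e_3 \), \( df_1=f_2\wedge f_3 \), and cyclically.

The isotropy representation is a sum of two copies of \( \bR^3 \). By Schur's
lemma, every invariant \( \SU(3) \)-structure has a unitary coframe
\[
\theta_a=z_1e_a+z_2f_a,\qquad z_1,z_2\in\bC,\qquad A=\im(\bar z_1z_2)\ne0,
\]
and \( (z_1,z_2) \) is unique up to multiplication by a cube root of unity. We put
\( z_3=-z_1-z_2 \) and call \( (z_1,z_2,z_3) \) a \emph{triangle}, with sides
\( z_j \). Permuting the factors of \( G \) permutes the sides. The volume of the
orbit is proportional to \( |A|^3 \).

Besides \( A^2 \), we shall need two more symmetric functions of the sides:
\[
P=z_1z_2z_3,\qquad
S=z_1\bar z_2\bar z_3+\bar z_1z_2\bar z_3+\bar z_1\bar z_2z_3.
\]
For real \( x,y \), put \( Z=xz_1+yz_2 \). The three numbers
\( \im(\bar z_jZ) \) are \( Ay \), \( -Ax \) and \( A(x-y) \). Multiplying them, we
find
\begin{equation}\label{eq:cubic}
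4A^3xy(x-y)=\im\bigl(\bar PZ^3-SZ^2\bar Z\bigr).
\end{equation}
The triangles of interest are those for which
\begin{equation}\label{eq:hl}
P=4A^2(1-ih),\qquad S=4iA^2\ell
\end{equation}
with \( h\in\bR \) and \( \ell\in\bC \). By \eqref{eq:cubic}, this is equivalent to
\( q(xz_1+yz_2)=Axy(x-y) \), where \( q \) is the real cubic form on \( \bC \)
given by
\[
q(Z)=\im\bigl((1+ih)Z^3-i\ell Z^2\bar Z\bigr).
\]

\begin{lemma}\label{lem:factor}
Given \( (h,\ell) \), a triangle satisfying \eqref{eq:hl} exists if and only if
\( q \) vanishes on three distinct real lines. It is then unique up to a
permutation of its sides. The condition holds whenever \( |\ell|^2<1+h^2 \).
\end{lemma}

\begin{proof}
The sides must span the three lines. Once the lines are ordered, the relation
\( z_1+z_2+z_3=0 \) fixes the sides up to a common real factor. Since \( q \) is
cubic and \( A \) is quadratic in this factor, there is exactly one choice for
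which \( q(xz_1+yz_2)=Axy(x-y) \). We obtain six triangles, and they are the
permutations of any one of them because \eqref{eq:hl} is symmetric. If
\( |\ell|<|1+ih| \), then \( q \) changes sign six times on the unit circle.
\end{proof}

\begin{proposition}\label{prop:flow}
A curve of triangles defines a nearly parallel \( \G_2 \)-structure if and only if
there are functions \( h,\ell \) such that \eqref{eq:hl} holds and each side solves
\begin{equation}\label{eq:linear}
Z'=\bigl(h+\tfrac i3\bigr)Z-\ell\bar Z.
\end{equation}
In that case \( A'=2hA \), and
\begin{equation}\label{eq:flow}
h'=-1-h^2-|\ell|^2,\qquad \ell'=\bigl(-4h+\tfrac83i\bigr)\ell+2\bar\ell^{\,2}.
\end{equation}
Conversely, if \( (h,\ell) \) solves \eqref{eq:flow} and a triangle evolves by
\eqref{eq:linear}, then \eqref{eq:hl} holds at all times as soon as it holds at
one.
\end{proposition}

\begin{proof}
To the cubic \( k_0x^3+3k_1x^2y+3k_2xy^2+k_3y^3 \) we associate the form
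\[
k_0e_{123}+k_1\sum f_1\wedge e_{23}+k_2\sum e_1\wedge f_{23}+k_3f_{123},
\]
where the sums are cyclic. Its exterior derivative is
\( -\frac12(k_1+k_2)\sigma^2 \), with \( \sigma=\sum e_a\wedge f_a \). Now
\( \omega=A\sigma \), the form \( \Omega \) corresponds to \( Z^3 \), and
\( d\sigma \) corresponds to \( 3xy(x-y) \). Hence
\( d\Omega=\frac12P\sigma^2 \), and the first equation of \eqref{eq:nhf} says that
\( \re P=4A^2 \). We can therefore define \( h \) and \( \ell \) by \eqref{eq:hl}.
The second equation reads
\[
\re(Z^2Z')=q(Z)-\tfrac43\im Z^3
=\re\bigl((h+\tfrac i3)Z^3-\ell Z^2\bar Z\bigr).
\]
As \( Z' \) is a real-linear function of \( Z \), this is \eqref{eq:linear}.

For arbitrary functions \( h,\ell \), equation \eqref{eq:linear} gives
\( A'=2hA \). It also shows that \( \hat P=P/4A^2 \) and \( \hat S=S/4A^2 \) solve
the real-linear system
\[
\hat P'=(i-h)\hat P-\ell\,\overline{\hat S},\qquad
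\hat S'=-\bigl(h+\tfrac i3\bigr)\hat S-3\ell\,\overline{\hat P}
-2\bar\ell\,\overline{\hat S}.
\]
The pair \( (1-ih,i\ell) \) solves this system precisely when \eqref{eq:flow}
holds. The remaining assertions follow.
\end{proof}

Multiplying the triangle by a cube root of unity \( \varepsilon \) replaces
\( \ell \) by \( \varepsilon^{-1}\ell \), so it is \( \ell^3 \) that has geometric
meaning. Reversing the parameter corresponds to
\begin{equation}\label{eq:reverse}
z_j(t)\mapsto\bar z_j(T-t),\qquad
(h,\ell)(t)\mapsto(-h,-\bar\ell)(T-t).
\end{equation}

\section{The torsion flow}

The locus \( \ell=0 \) is invariant under \eqref{eq:flow}, and describes the sine
cone over the nearly-K\"ahler \( S^3\times S^3 \). Away from it we write
\( \ell=re^{i\chi/3} \) with \( r>0 \), and set
\[
X=r\cos\chi,\quad Y=r\sin\chi,\quad Q=1+h^2+r^2,\quad w=4-3Y,\quad \eta=r^2/Q.
\]
The flow becomes
\begin{equation}\label{eq:polar}
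h'=-Q,\qquad r'=2r(X-2h),\qquad \chi'=2w,
\end{equation}
and it follows that
\begin{gather}
X'=-4hX+2X^2+6Y^2-8Y,\qquad Y'=8X-4hY-4XY,\label{eq:XY}\\
\bigl(r^2(2-Y)\bigr)'=-4hr^2w.\label{eq:Pi}
\end{gather}

\subsection{Singular orbits}

Let \( K_j\cong\SU(2)^2 \) be the subgroup of \( G \) on which the two components
other than \( g_j \) agree. A neighbourhood of a singular orbit \( G/K_1 \) is
modelled on \( \bH\times S^3 \), with coordinates \( (tp_1,p_2) \). We first single
out the solutions that can occur there.

\begin{lemma}\label{lem:ivp}
Put \( k=r^2-h^2 \) and \( \tau=1/h \). For each \( c\in\bR \) there is a solution
\( \Sol_c \) of \eqref{eq:polar}, defined for small \( t>0 \), along which
\( \tau=2t+O(t^3) \), \( X>0 \), \( \chi\to0 \) and
\begin{equation}\label{eq:expansion}
k=c+O(\tau^2),\qquad Y=1+\tfrac16(c-1)\tau^2+O(\tau^4).
\end{equation}
Here \( k \) and \( Y \) are analytic functions of \( (\tau^2,c) \), and \( \tau \)
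is an odd analytic function of \( t \).

Any solution along which \( h\to+\infty \) as \( t\to0 \), with \( X>0 \) and with
\( k,Y \) bounded, is one of the \( \Sol_c \), up to adding a multiple of
\( 2\pi \) to \( \chi \).
\end{lemma}

\begin{proof}
Put \( s=\tau^2 \), so that \( X=h\sqrt{1+s(k-Y^2)} \). We have
\begin{gather*}
\tau'=2+s(1+k),\qquad k'=2h(1-k)+4r^2(X-h),\\
Y'=4(h+X)(1-Y)+4(X-h).
\end{gather*}
With \( s \) as the independent variable, this gives
\[
2s\frac{dk}{ds}=1-Y^2+sF_1,\qquad 2s\frac{dY}{ds}=4(1-Y)+sF_2,
\]
where the \( F_j(s,k,Y) \) are analytic near \( s=0 \), and
\( F_2(0,k,1)=k-1 \). For a bounded solution, the second equation shows that
\( y=(Y-1)/s \) is bounded, and then the first shows that \( k \) has a limit
\( c \). The system is thus equivalent to
\[
y(s)=\frac1{2s^3}\int_0^su^2F_2\,du,\qquad
k(s)=c+\frac12\int_0^s\bigl(F_1-y(2+uy)\bigr)\,du.
\]
For small \( s \), the right-hand sides define a contraction in a supremum norm
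that gives \( y \) a small weight. This holds both for continuous functions and
for holomorphic functions of \( (s,c) \), whence existence, uniqueness and
analyticity. Finally \( y(0)=(c-1)/6 \), and the equation for \( \tau' \) recovers
\( t \).
\end{proof}

The next result recovers, in our variables, the local solutions found by
Podest\`a \cite{Pod}.

\begin{proposition}\label{prop:smooth}
If an invariant nearly parallel structure extends smoothly over a singular orbit
\( G/K_j \) at \( t=0 \), then its torsion is one of the solutions \( \Sol_c \).

Conversely, let \( c<1 \). Then \( \Sol_c \) is the torsion of a curve of
triangles, exactly one side of which vanishes at \( t=0 \). If this side is
\( z_j \), the structure extends smoothly over \( G/K_j \), and
\( z_j=\frac i2t+O(t^2) \).
\end{proposition}

\begin{proof}
If the structure extends, the volume of the orbits is \( t^3 \) times a smooth,
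even, positive function. Hence \( h=A'/2A \) differs from \( 1/2t \) by a smooth odd
function, and \( r^2=-1-h'-h^2 \) differs from \( 1/4t^2 \) by a smooth even one.
It follows that \( k \) is bounded, that \( X=2h+r'/2r=1/2t+O(t) \), and that
\( Y^2=r^2-X^2 \) is bounded. Lemma~\ref{lem:ivp} applies.

For the converse, note that \( r^2<1+h^2 \) for small \( t \). The triangles are
therefore provided by Lemma~\ref{lem:factor} and Proposition~\ref{prop:flow}.
Write \( \ell=\ell_1+i\ell_2 \). From \( \ell^3=r^2(X+iY) \) we see that
\( \ell_1-1/2t \) is odd and analytic, whilst \( \ell_2 \) is even and analytic
with \( \ell_2(0)=\frac13 \). The substitution \( Z=u+itv \) turns
\eqref{eq:linear} into
\begin{equation}\label{eq:uv}
u'=(h-\ell_1)u-t\bigl(\tfrac13+\ell_2\bigr)v,\qquad
v'=\frac{\frac13-\ell_2}{t}\,u+\Bigl(h+\ell_1-\frac1t\Bigr)v.
\end{equation}
This is a regular system with odd analytic coefficients. So each side is analytic
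at \( t=0 \), with even real part and odd imaginary part, and
\( A=A_1t+O(t^3) \) with \( A_1\neq0 \).

By \eqref{eq:hl}, \( P=-2iA_1^2t+O(t^2) \), so exactly one side vanishes at
\( t=0 \). After a permutation, \( z_1=ibt+O(t^2) \) and
\( z_2(0)=\zeta\in\bR\setminus\{0\} \). Then \( A_1=-b\zeta \) and
\( P=-ib\zeta^2t+O(t^2) \), which forces \( b=\frac12 \).

On \( \bH\times S^3 \) the forms \( t\,dt \), \( f_a \) and
\( \epsilon_a=t^2e_a \) are smooth. So are
\( d\epsilon_1=2t\,dt\wedge e_1+t^2e_{23} \) and
\( \epsilon_1\wedge d\epsilon_1=t^4e_{123} \). The expansions above show that
\[
\re z_1^3=t^4m_0,\quad \re(z_1^2z_2)=t^2m_1,\quad \re(z_1z_2^2)=t^2m_2,\quad
A=2tm_1+t^3m_3,
\]
where the \( m_j \) are even and analytic, and \( m_1(0)=-\zeta/4 \). Consequently
\begin{multline*}
\varphi=m_0\,\epsilon_1\wedge d\epsilon_1
+\sum f_a\wedge(m_1\,d\epsilon_a+m_3\,t\,dt\wedge\epsilon_a)\\
+m_2\sum\epsilon_1\wedge f_{23}+\re(z_2^3)f_{123}
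\end{multline*}
is smooth. In Cartesian coordinates \( x_0,\dots,x_3 \) on \( \bH \), its value on
the singular orbit is
\( \zeta^3f_{123}+\zeta\sum f_1\wedge(dx_0\wedge dx_1-dx_2\wedge dx_3) \), which
defines a \( \G_2 \)-structure.
\end{proof}

\begin{example}\label{ex:spheres}
Direct substitution shows that \( \Sol_1 \) is
\[
h=\cot2t,\qquad r=1/\sin2t,\qquad \chi=2t,
\]
and that \( \Sol_{1/9} \) is the straight line \( \ell=h+\frac i3 \), on which
\[
r=\frac1{3\sin(\chi/3)},\qquad h=r\cos(\chi/3).
\]
They reach \( h=0 \) at \( \chi=\pi/2 \) and \( \chi=3\pi/2 \), respectively.

These two solutions come from the round and the squashed sphere, with the standard
action of \( \Sp(1)^3\subset\Sp(2)\times\Sp(1) \). Indeed, both metrics fibre over
a round \( S^4 \), of curvature \( \lambda^2=4 \) and \( \lambda^2=20/9 \),
respectively, and the orbits are the preimages of concentric spheres. Hence \( A \)
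is proportional to \( \sin\lambda t \), and \( k=-1-h'-2h^2=\lambda^2/2-1 \).
\end{example}

\subsection{Monotonicity}

The function \( h \) is strictly decreasing, and by \eqref{eq:polar} the
derivatives of \( \log r \) and \( \chi \) with respect to \( h \) are bounded by
\( 3 \) and \( 11 \). So \( \Sol_c \) reaches \( h=0 \). Throughout the rest of this
section we assume \( h\geqslant0 \), and regard \( r \) and \( \chi \) as functions
of \( (c,h) \). Since \( \chi'=8 \) whenever \( \chi\in\pi\mathbb Z \), the function
\( \chi \) is positive, and the condition \( \chi\leqslant\pi \) defines an initial
interval of each solution.

The object of study is the pair of derivatives at fixed \( h \),
\[
\alpha=\partial_c\log r,\qquad \beta=-\partial_c\chi.
\]
We have \( \partial_cX=X\alpha+Y\beta \), \( \partial_cY=Y\alpha-X\beta \) and
\( \partial_cQ=2r^2\alpha \). Differentiating \eqref{eq:polar} gives
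\begin{equation}\label{eq:var}
\alpha'=\bigl(2X+4\eta(2h-X)\bigr)\alpha+2Y\beta,\qquad
\beta'=(6Y+4\eta w)\alpha-6X\beta,
\end{equation}
and \eqref{eq:expansion} gives
\begin{equation}\label{eq:init}
\alpha=\tfrac12\tau^2+O(\tau^4),\qquad \beta=\tfrac13\tau^3+O(\tau^5).
\end{equation}
We shall prove that \( \alpha \) and \( \beta \) remain positive. This is easy
during the first half-turn of \( \chi \). Let
\( \vartheta=\operatorname{arccot}h\in(0,\pi/2] \).

\begin{lemma}\label{lem:first}
\begin{enumerate}
\item For every \( c \), we have \( \alpha,\beta>0 \) as long as
\( \chi\leqslant\pi \).
\item If \( c>1 \), then \( \chi<\vartheta \). If \( c<1 \), then
\( \chi>\vartheta \).
\item If \( c<1 \), then \( Y<1 \) and \( r^2<1+h^2 \); in particular \( w>1 \) and
\( \eta<\frac12 \). Moreover, \( r<1 \) once \( \chi\geqslant\pi/2 \).
\end{enumerate}
\end{lemma}

\begin{proof}
At \( Y=2 \) we have \( Y'=-8h \), so \( Y\leqslant2 \). For
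\( 0\leqslant Y\leqslant2 \), both \( 2Y \) and \( 6Y+4\eta w \) are non-negative,
because \( 0<\eta<1 \). These are the off-diagonal coefficients of \eqref{eq:var},
so (1) follows from \eqref{eq:init}.

By (1), if \( \chi(c,h)\leqslant\pi \), then \( \chi \) decreases and \( r \)
increases as \( c \) increases from that value. Comparing with \( \Sol_1 \), on
which \( \chi=\vartheta \), we obtain (2).

Now let \( c<1 \). As long as \( \chi\leqslant\pi \), the same comparison gives
\( r<1/\sin\vartheta \), and therefore \( X<h \). Initially \( Y<1 \), and at
\( Y=1 \) we would have \( Y'=4(X-h)<0 \). This proves the first two inequalities
of (3) for \( \chi\leqslant\pi \). At \( \chi=\pi/2 \) we have \( r=Y<1 \), so that
\( r^2(2-Y)<1 \). By \eqref{eq:Pi} this quantity does not increase while
\( r\leqslant1 \), whereas it is at least \( 1 \) when \( r=1 \). Hence \( r<1 \)
from then on, which completes the proof.
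\end{proof}

Where \( Y<0 \), the off-diagonal coefficients of \eqref{eq:var} may be negative.
We deal with this by bounding the ratio \( \beta/\alpha \) from both sides.

\begin{proposition}\label{prop:monotone}
For all \( c\in\bR \) and \( h\geqslant0 \), we have \( \alpha>0 \) and
\( \beta>0 \).
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:first} we may assume \( c<1 \). Let \( J \) be the largest
initial interval on which \( \alpha>0 \), and put \( D=r-X \), so that
\( 0\leqslant D\leqslant2r \).

\smallskip\noindent\emph{Step 1: \( \beta>0 \) on \( \bar J \).}
The ratio \( m=\beta/\alpha \) and the function \( D \) satisfy
\begin{gather*}
m'=6Y+4\eta w-\bigl(8X+4\eta(2h-X)\bigr)m-2Ym^2,\\
D'=8Y-(4h+6r+4X)D.
\end{gather*}
Initially \( m\sim\frac23\tau \) and \( D\sim\frac12\tau \), so
\( m>\frac34D \). At a point where \( m=\frac34D \),
\[
m'-\tfrac34D'=4\eta w+\tfrac34D\bigl[4h(1-2\eta)+6r-4(1-\eta)X-\tfrac32YD\bigr].
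\]
As \( Y<1 \) and \( \eta<\frac12 \), the bracket is at least
\( \frac92r-(\frac52-4\eta)X\geqslant2r \). Thus \( m>\frac34D\geqslant0 \)
throughout \( J \). Since \( \alpha \) and \( \beta \) cannot vanish together,
\( \beta>0 \) on \( \bar J \).

\smallskip\noindent\emph{Step 2: the range \( \chi\leqslant3\pi/2 \).}
On \( \bar J \) define
\[
n=w\alpha/\beta+X-2h,\qquad N=n+2h.
\]
To compute \( n' \), put \( V=w\alpha/\beta=N-X \). Equations \eqref{eq:XY} and
\eqref{eq:var} give
\[
wN'=-(6Y+4\eta w)V^2+\bigl(8X-12XY+12hY+4\eta w(2h-X)\bigr)V+w(2X^2-4hX).
\]
The right-hand side factorises as \( (2h-N)(6YN-8X+4\eta wV) \). Therefore
\begin{equation}\label{eq:n}
n'=2Q-n\Lambda,\qquad \Lambda=\frac{6YN-8X}{w}+4\eta(N-X).
\end{equation}
Initially \( n\sim1/2\tau \), and \( n'>0 \) wherever \( n=0 \). So \( n>0 \) on
\( \bar J \). If \( \alpha \) vanishes at the end of \( J \), then at that point
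\begin{equation}\label{eq:bad}
n=X-2h.
\end{equation}
This is impossible if \( X\leqslant0 \). Together with Lemma~\ref{lem:first}, it
shows that \( \alpha \), \( \beta \) and \( n \) are positive as long as
\( \chi\leqslant3\pi/2 \), for every \( c<1 \).

\smallskip\noindent\emph{Step 3: comparison with the squashed sphere.}
By Step 2, \( \chi(c,0) \) is strictly decreasing in \( c \) wherever it is at most
\( 3\pi/2 \). It equals \( 3\pi/2 \) at \( c=1/9 \). This finishes the proof for
\( c\geqslant1/9 \), and shows that \( \Sol_c \) reaches \( \chi=3\pi/2 \) when
\( c<1/9 \), which we now assume.

Since \( \chi'>0 \), we can use \( \chi \) as the independent variable. The
derivative of \( \log r \) with respect to \( c \) at fixed \( \chi \) is
\( \alpha+\beta(X-2h)/w=\beta n/w \), which is positive for
\( \chi\leqslant3\pi/2 \). By Example~\ref{ex:spheres},
\begin{equation}\label{eq:rbound}
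r\leqslant\tfrac23\quad\text{for }\tfrac\pi2\leqslant\chi\leqslant\tfrac{3\pi}2,
\qquad r\leqslant\tfrac13\quad\text{at }\chi=\tfrac{3\pi}2.
\end{equation}

\smallskip\noindent\emph{Step 4: \( n>\frac13 \) for \( \chi\leqslant3\pi/2 \).}
By \eqref{eq:n}, it is enough to prove that \( \Lambda<6Q \) when
\( N=2h+\frac13 \). We use the inequality \( Q\geqslant2h\sqrt{1+r^2} \).

Suppose \( \chi\leqslant\pi/2 \), and put \( \rho=\min(1,r) \). Then
\( X\geqslant0 \) and \( Y/w\leqslant\rho \), so
\( \Lambda\leqslant(6\rho+4\eta)N \). Now
\[
6Q-6\rho N\geqslant4+6(r^2-\rho^2),\qquad
4\eta N\leqslant\frac{4r^2}{\sqrt{1+r^2}}+\frac23.
\]
For \( r\leqslant1 \) the last expression is at most \( 2\sqrt2+\frac23<4 \). For
\( r\geqslant1 \) it is less than \( 4r^2\leqslant4+6(r^2-1) \). In both cases
\( \Lambda<6Q \).

Suppose next that \( \pi/2\leqslant\chi\leqslant3\pi/2 \). Then
\( r\leqslant\frac23 \) and \( w\geqslant2 \), so
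\[
\Lambda\leqslant(3r+4\eta)N+4r+4\eta r\leqslant6rh+5r+8r^2.
\]
Hence \( 6Q-\Lambda\geqslant6-5r-\frac72r^2\geqslant\frac{10}9 \).

\smallskip\noindent\emph{Step 5: the range \( \chi\geqslant3\pi/2 \).}
By \eqref{eq:Pi} and \eqref{eq:rbound}, we have
\( r^2(2-Y)\leqslant\frac7{27} \) in this range. The left-hand side is at least
\( \frac38 \) when \( r=\frac12 \), so \( r<\frac12 \). Consequently
\( Y/w\leqslant\frac15 \) and \( \eta\leqslant\frac15 \).

At \( \chi=3\pi/2 \) we have \( n>\frac13\geqslant r \). At a later point of
\( \bar J \) where \( n=r \), equation \eqref{eq:n} gives
\[
n'-r'=2Q-rD\Bigl(\frac{6Y}w+4\eta\Bigr)-rh\Bigl(\frac{12Y}w+8\eta-4\Bigr)
\geqslant2Q-4r^2>0.
\]
So \( n>r \) on the rest of \( \bar J \). This rules out \eqref{eq:bad}, and
\( \alpha \) never vanishes.
\end{proof}

\subsection{The sine cone limit}

Along the sine cone, \( h \) decreases from \( +\infty \) to \( 0 \) in time
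\( \pi/2 \), and near the sine cone \( \chi' \) is close to \( 8 \). This accounts
for the value of the following limit.

\begin{lemma}\label{lem:limit}
As \( c\to-\infty \), we have \( \chi(c,0)\to4\pi \).
\end{lemma}

\begin{proof}
Let \( c<1 \) and \( \varrho=r\sin\vartheta \). By Lemma~\ref{lem:first},
\( \varrho<1 \) and \( |Y|<1 \). Since \( \vartheta'=1+\varrho^2 \),
\[
4\pi-\chi(c,0)=\int_0^{\pi/2}\frac{8\varrho^2+6Y}{1+\varrho^2}\,d\vartheta.
\]
By dominated convergence, it suffices to show that \( \varrho\to0 \) for each
\( \vartheta \).

As long as \( \chi\leqslant\pi \) we have \( \chi'\leqslant8\vartheta' \), so this
range contains the interval \( \vartheta\leqslant\pi/8 \). There
\( \chi>\vartheta \) gives \( X\leqslant\varrho h \), and hence
\[
(\log\varrho)'=2X-(3-\varrho^2)h\leqslant-(1-\varrho)(3+\varrho)h
\leqslant-2(1-\varrho)\vartheta'\cot\vartheta.
\]
This says that \( (1-\varrho)/(\varrho\sin^2\vartheta) \) is non-decreasing. Its
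initial value is \( (1-c)/2 \), because
\( 1-\varrho^2=(1-k)\sin^2\vartheta \). Thus
\( \varrho\leqslant2/((1-c)\sin^2\vartheta) \) for \( \vartheta\leqslant\pi/8 \).
The remaining values of \( \vartheta \) are covered by the bound
\( |d\log r/dh|\leqslant3 \).
\end{proof}

\begin{corollary}\label{cor:spiral}
The function \( c\mapsto r(c,0) \) is injective. There are exactly four values of
\( c \) for which \( X(c,0)=0 \), namely \( c_0=1>c_1=1/9>c_2>c_3 \), and
\( \chi(c_\nu,0)=(2\nu+1)\pi/2 \).
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:monotone}, \( r(c,0) \) is strictly increasing and
\( \chi(c,0) \) is strictly decreasing. The latter is positive, takes the value
\( \pi/2 \) at \( c=1 \), and has supremum \( 4\pi \).
\end{proof}

\section{Uniqueness of the four examples}

From now on, \( (M,\varphi) \) is a closed, simply-connected nearly parallel
\( \G_2 \)-manifold. We shall use the following facts from \cite{Bar,FKMS}. The
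structure is defined by a unit Killing spinor. The space of Killing spinors with
the same Killing constant has dimension one, two or three, unless \( M \) is the
round sphere. If the dimension is at least two, then \( M \) is Sasaki-Einstein,
and each orthonormal pair of Killing spinors determines a unit Killing field. If it
is one, then \( M \) is called \emph{proper}; equivalently, its cone has holonomy
\( \Spin(7) \). In the proper case every Killing field preserves \( \varphi \). The
proper homogeneous examples are the squashed sphere, the Berger space
\( \SO(5)/\SO(3) \) and the Aloff-Wallach spaces.

\subsection{Closing up}

\begin{theorem}\label{thm:four}
Up to isomorphism, there are exactly four pairs consisting of a closed,
simply-connected nearly parallel \( \G_2 \)-manifold and an action of
\( G=\SU(2)^3 \) by automorphisms whose principal isotropy algebra is the diagonal
\( \su(2) \). They are \( M_0,\dots,M_3 \) of Table~\ref{table:four}.
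\end{theorem}

\begin{proof}
The orbit space is an interval \( [0,T] \), and there are no exceptional orbits
\cite[Lemma 1.6]{GWZ}. The only subalgebras that properly contain the diagonal are
those of the \( K_j \) and of \( G \). A fixed point is impossible, as the
principal orbits are not spheres. So both singular orbits have codimension four.
The regular part is therefore simply-connected, the principal isotropy group is
\( H \), and each singular isotropy group is one of the \( K_j \).

By Proposition~\ref{prop:smooth}, the torsion is a solution \( \Sol_{c_+} \), and
its reversal \eqref{eq:reverse} is a solution \( \Sol_{c_-} \). Reversal acts by
\( (r,X)\mapsto(r,-X) \). At the unique time where \( h=0 \), we thus have
\[
r(c_+,0)=r(c_-,0),\qquad X(c_+,0)=-X(c_-,0).
\]
By Corollary~\ref{cor:spiral}, \( c_+=c_-=c_\nu \) for some
\( \nu\in\{0,1,2,3\} \). Lemma~\ref{lem:factor} shows that \( \nu \) determines the
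structure on the regular part, up to permuting the factors of \( G \). It therefore
determines the metric completion \( M \) as well. Different values of \( \nu \) give
different volume functions of the orbits, since \( k=-1-h'-2h^2 \).

It remains to construct the four manifolds. For \( \nu=0,1 \) they are given by
Example~\ref{ex:spheres}. Let \( \nu=2 \) or \( 3 \), and let \( T/2 \) be the time
at which \( \Sol_{c_\nu} \) reaches \( h=0 \). At this time
\[
\varepsilon=-\bar\ell/\ell=e^{2\pi i(1-\nu)/3}
\]
is a cube root of unity. The solution
\( (-h,-\varepsilon^{-1}\bar\ell)(T-t) \) of \eqref{eq:flow} agrees with
\( (h,\ell) \) at \( T/2 \). Hence \( (h,\ell) \) extends to \( (0,T) \) and is
invariant under this symmetry. Take the triangles of
Proposition~\ref{prop:smooth}, labelled so that \( z_1(0)=0 \). By
Lemma~\ref{lem:factor}, the functions \( \varepsilon\bar z_j(T-t) \) are a
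permutation of the \( z_j(t) \). So the structure also extends over a singular
orbit \( G/K_j \) at \( t=T \), where \( j \) is determined by
\( z_j(t)=\varepsilon\bar z_1(T-t) \). If \( j=1 \), the resulting manifold is the
double of \( D^4\times S^3 \), that is, \( S^4\times S^3 \). Otherwise we may assume
\( j=2 \), and it is the join \( S^7 \) of two three-spheres.

To find \( j \), we locate \( z_1 \) at the time when \( h=0 \), for all \( c<1 \).
Then \( r<1 \), and
\[
q(e^{i\psi})=\sin3\psi-r\cos(\psi+\chi/3).
\]
This function has alternating signs at the odd multiples of \( \pi/6 \), so exactly
one root lies in each of the six sectors between them. The side \( z_1 \) is the
solution of \eqref{eq:uv} with \( u(0)=0 \) and \( v(0)=\frac12 \). It depends
continuously on \( c \), and so stays in one sector. For \( c=1/9 \), the system
\eqref{eq:uv} reads \( u'=-\frac23tv \), \( (tv)'=2htv \), which places \( z_1 \)
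in the open second quadrant. The only root there has \( \sin^2\psi=\frac56 \).
Therefore
\[
\pi/2<\arg z_1<5\pi/6\qquad\text{for all }c<1.
\]
The axis of the reflection \( Z\mapsto\varepsilon\bar Z \) has argument
\( \pi(1-\nu)/3 \) modulo \( \pi \). For \( \nu=3 \) it misses this sector, so
\( j\ne1 \). For \( \nu=2 \) the reflection preserves the sector, which contains
only one side, so \( j=1 \).
\end{proof}

\subsection{The classification}

We now show that no other large group gives anything new.

\begin{lemma}\label{lem:groups}
Suppose that a compact connected group of dimension at least eight acts effectively
and non-transitively on \( (M,\varphi) \). Then either \( M \) is Sasaki-Einstein,
or the group is covered by \( \SU(2)^3 \) and the action is as in
Theorem~\ref{thm:four}.
\end{lemma}

\begin{proof}
Let \( \g \) be the Lie algebra of the group, \( \lh \) a principal isotropy
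algebra, and \( \kappa \) the cohomogeneity. Then
\( \dim\g=7-\kappa+\dim\lh \), and \( \lh\subset\g_2 \) acts trivially on the normal
space. If \( \kappa\geqslant2 \), then \( \lh \) lies in the stabiliser
\( \su(2) \) of two vectors. This forces \( \kappa=2 \), \( \lh=\su(2) \) and
\( \g\cong\lh\oplus\bC^2\oplus\bR \) as an \( \lh \)-module. The summand
\( \bC^2 \) cannot occur if every simple ideal of \( \g \) is \( \su(2) \), so
\( \g=\su(3) \).

If \( \kappa=1 \), the list of principal orbits in \cite{CS} leaves three
possibilities: \( \g \) is simple; \( \g=3\su(2) \) with \( \lh \) diagonal; or
\( \g=\su(3)\oplus\bR \) with \( \lh=\su(2) \) acting on the tangent space as
\( \bC^2\oplus\bR^3 \). In the first case \( M \) is the round sphere, again by
\cite{CS}.

We are left with an action of \( \SU(3) \) for which an open subset of \( M \) is
locally the product of \( S^5=\SU(3)/\SU(2) \) and a surface. Let \( \xi \) be the
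Hopf vector field on the first factor. Along the fixed set of \( \SU(2) \) it
agrees with the vector field \( \xi_0 \) generated by
\( \diag(i,-\frac i2,-\frac i2)\in\su(3) \). The linearisation \( B \) of
\( \xi-\xi_0 \) there is \( \frac32i \) on \( \bC^2 \) and zero on \( \bR^3 \). Now
\( B \) annihilates every \( \SU(2) \)-invariant inner product. It does not
annihilate \( \varphi \), since the elements of \( \g_2 \) that vanish on
\( \bR^3 \) are those of \( \lh \). By \( \SU(3) \)-invariance, \( \xi \) is a local
Killing field that does not preserve \( \varphi \). Einstein metrics are analytic,
and on a simply-connected analytic manifold local Killing fields extend globally
\cite{Nomizu}. So \( M \) is not proper.
\end{proof}

\begin{theorem}\label{thm:main}
Let \( (M,\varphi) \) be a closed, simply-connected nearly parallel
\( \G_2 \)-manifold whose automorphism group has dimension at least eight. Then
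\( M \) is homogeneous, or Sasaki-Einstein, or isomorphic to one of
\[
M_2\cong S^3\times S^4,\qquad M_3\cong S^7.
\]
These two manifolds are proper and inhomogeneous, and their Lie algebra of Killing
fields is \( 3\su(2) \).

In particular, the closed, simply-connected seven-manifolds whose cone has holonomy
\( \Spin(7) \) and whose isometry group has dimension at least eight are the proper
homogeneous examples, \( M_2 \) and \( M_3 \).
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:groups} and
Theorem~\ref{thm:four}. Let \( M \) be \( M_2 \) or \( M_3 \).

Suppose that the space of Killing spinors has dimension two or three. The
semi-simple group \( G \) fixes one of them, and so acts trivially on its
complement. Then \( M \) has a \( G \)-invariant unit Killing field. But the only
invariant unit vector fields on the regular part are
\( \pm\partial/\partial t \), and these are not Killing. Next, suppose that \( M \)
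is round. The singular orbit \( G/K_1 \) is a component of the fixed set of
\( (-1,1,1) \), hence a great three-sphere. The volume of its tubes gives
\( h=\cot2t \) and \( c=1 \), a contradiction. So \( M \) is proper.

If \( M \) were homogeneous, it would be the squashed sphere, since the Berger
space has torsion in its cohomology and the Aloff-Wallach spaces have
\( b_2=1 \). Every subalgebra \( 3\su(2) \) of
\( \mathfrak{sp}(2)\oplus\mathfrak{sp}(1) \) is conjugate to the standard one, so
we would have \( c=1/9 \), which is false. Thus the identity component of the
isometry group preserves \( \varphi \) and is not transitive. By
Lemma~\ref{lem:groups}, its Lie algebra is \( 3\su(2) \).

The last assertion holds because isometries in the identity component preserve a
proper structure.
\end{proof}

\begin{remark}
The theorem fails for groups of dimension seven. The \( 3 \)-Sasakian manifolds
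\( \mathcal S(1,1,p) \) of \cite{BGM} have
\( H^4(\mathcal S(1,1,p);\mathbb Z)=\mathbb Z_{2p+1} \), and for
\( p\equiv2\bmod 3 \) they are not homotopy equivalent to compact homogeneous
spaces. Squashing gives each of them a proper nearly parallel structure
\cite{FKMS,GS}, which is invariant under a group with Lie algebra
\( \mathfrak u(2)\oplus\su(2) \).
\end{remark}

\begin{remark}
B\"ohm \cite{Bohm} also found inhomogeneous Einstein metrics on \( S^7 \) and
\( S^3\times S^4 \). His metrics are invariant under
\( \SO(4)\times\SO(4) \) or \( \SO(3)\times\SO(5) \), so they differ from those of
\( M_2 \) and \( M_3 \).
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bar}
C.~B\"ar, \emph{Real Killing spinors and holonomy}, Comm. Math. Phys.
\textbf{154} (1993), 509--521.

\bibitem{Bohm}
C.~B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and
other low-dimensional spaces}, Invent. Math. \textbf{134} (1998), 145--176.

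\bibitem{BGM}
C.~P. Boyer, K.~Galicki and B.~M. Mann, \emph{The geometry and topology of
3-Sasakian manifolds}, J. Reine Angew. Math. \textbf{455} (1994), 183--220.

\bibitem{BS}
R.~L. Bryant and S.~M. Salamon, \emph{On the construction of some complete metrics
with exceptional holonomy}, Duke Math. J. \textbf{58} (1989), 829--850.

\bibitem{CS}
R.~Cleyton and A.~Swann, \emph{Cohomogeneity-one \( \G_2 \)-structures}, J. Geom.
Phys. \textbf{44} (2002), 202--220.

\bibitem{CM}
D.~Conti and T.~B. Madsen, \emph{Invariant torsion and \( \G_2 \)-metrics}, Complex
Manifolds \textbf{2} (2015), 140--167.

\bibitem{FIMU}
M.~Fern\'andez, S.~Ivanov, V.~Mu\~noz and L.~Ugarte, \emph{Nearly hypo structures
and compact nearly K\"ahler 6-manifolds with conical singularities}, J. London
Math. Soc. \textbf{78} (2008), 580--604.

\bibitem{FH}
L.~Foscolo and M.~Haskins, \emph{New \( \G_2 \)-holonomy cones and exotic nearly
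K\"ahler structures on \( S^6 \) and \( S^3\times S^3 \)}, Ann. of Math.
\textbf{185} (2017), 59--130.

\bibitem{FKMS}
Th.~Friedrich, I.~Kath, A.~Moroianu and U.~Semmelmann, \emph{On nearly parallel
\( \G_2 \)-structures}, J. Geom. Phys. \textbf{23} (1997), 259--286.

\bibitem{GS}
K.~Galicki and S.~Salamon, \emph{Betti numbers of 3-Sasakian manifolds}, Geom.
Dedicata \textbf{63} (1996), 45--68.

\bibitem{GWZ}
K.~Grove, B.~Wilking and W.~Ziller, \emph{Positively curved cohomogeneity one
manifolds and 3-Sasakian geometry}, J. Differential Geom. \textbf{78} (2008),
33--111.

\bibitem{Nomizu}
K.~Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of
Math. \textbf{72} (1960), 105--120.

\bibitem{Pod}
F.~Podest\`a, \emph{Nearly parallel \( \G_2 \)-structures with large symmetry
group}, Canad. J. Math. \textbf{73} (2021), 339--359.

\bibitem{SS}
S.~Salamon and R.~Singhal, \emph{New inhomogeneous nearly \( \G_2 \)-metric on the
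Berger space and a sine cone desingularisation}, arXiv:2609.37265.

\bibitem{Glue}
\emph{A gluing construction for nearly K\"ahler and nearly parallel
\( \G_2 \)-structures}, arXiv:2612.29430.

\end{thebibliography}

\end{document}
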